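# The speed of sound as a speed limit: Hamiltonian friction in a Bose gas for all finite-energy data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fröhlich, Gang and Soffer predicted that a particle moving through a Bose–Einstein condensate radiates until it is no longer supersonic. Previous proofs are perturbative and omit the nonlinearity of the gas. For the full nonlinear system with repulsive potentials, we prove that every finite-energy solution satisfies $|X_t-X_s|\le (c+\varepsilon)|t-s|+C_\varepsilon$, where $c$ is the speed of sound. In the Bogoliubov limit we prove $\limsup_{t\to\infty}|\dot X_t|\le c$ for all finite-energy solutions. In particular, the particle velocity in the ideal gas always tends to zero.

## 1. Introduction

### 1.1 The problem

After rescaling, the mean-field equations of [1] for a particle $X_t\in\mathbb R^3$ of mass $M>0$ in a condensate $\psi$ are

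$$
i\partial_t\psi=-\tfrac12\Delta\psi+\big(W(x-X_t)+\Phi*(|\psi|^2-1)\big)\psi,\qquad
M\ddot X_t=\int\nabla W(x-X_t)\,|\psi|^2dx, \tag{1}
$$

with $\psi\to1$ at infinity. Write $\hat f(k)=\int e^{-ik\cdot x}f\,dx$ and $D=-i\nabla$. The dispersion relation and the speed of sound are

$$
\omega(k)=|k|\big(\hat\Phi(k)+|k|^2/4\big)^{1/2},\qquad c=\hat\Phi(0)^{1/2}.
$$

For the contact interaction $\hat\Phi\equiv c^2$, the *Bogoliubov limit* of (1) is

$$
i\partial_t\beta=-\tfrac12\Delta\beta+2c^2\operatorname{Re}\beta+W(x-X_t),\qquad
M\ddot X_t=2\int\nabla W(x-X_t)\operatorname{Re}\beta\,dx. \tag{2}
$$

The prediction of [1] is that Cherenkov radiation slows the particle until its speed is at most $c$.

### 1.2 Previous results

* For (2) with $c=0$, Fröhlich, Gang and Soffer [1, 2] proved $\dot X_t\to0$, with a rate, for small initial velocity and a small localized initial field. Egli and Gang [3] obtained a small-data result for (1) with $\Phi=0$.
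* For (2) with $c>0$, subsonic motion was treated for fields close to a travelling wave in [4], and for small fields in [5].
* For supersonic motion in (2), Fröhlich and Gang [6] proved convergence to sonic motion. They assume weak coupling, a small localized field, $1.1c\le|\dot X_0|\le10c$, and $W=(-\Delta)^nV$ with $n\ge3/4$. The last condition forces $\int W=0$.
* Léger [7] allowed any initial velocity in (2), in dimension five, again with weak coupling, a small field and $\int W=0$.

I know of no friction theorem for (1) with $\Phi\neq0$, the "G-model" of [2, 6]. For the gas without a particle, Gravejat [8], Mariş [9] and de Laire [10] excluded supersonic travelling waves. Their results concern steady solutions only.

### 1.3 The nonlinear system

We assume:

**(W)** $W\not\equiv0$ is a radial Schwartz function, nonincreasing in $|x|$.

**(Φ)** $\hat\Phi(k)=\int e^{-\sigma|k|^2/2}\mu(d\sigma)$, where $\mu\ge0$ is a finite measure with compact support in $[0,\infty)$, and $m:=\int\sigma\,d\mu<2/3$.

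This includes the ideal gas ($\mu=0$), the Gross–Pitaevskii equation with any coupling ($\mu$ supported at $0$), and short-range Gaussian interactions. Within this family, Landau's critical velocity $\inf\omega(k)/|k|$ equals $c$ exactly when $m\le1/2$, so all such cases are covered.

Put $\rho=|\psi|^2$, $\eta=\rho-1$ and $\dot H^1=\{u\in L^6:\nabla u\in L^2\}$. A *solution of energy at most $E$* is a distributional solution of (1) with $X\in C^2(\mathbb R)$ and $\psi-1\in C(\mathbb R;\dot H^1)$, with $\eta_t\in L^2$ if $c>0$, such that for all $t$

$$
\tfrac M2|\dot X|^2+\int\Big(\tfrac12|\nabla\psi|^2+W(x-X)\rho+\tfrac12\eta\,\Phi*\eta\Big)dx\le E .
$$

Global solutions come from the usual fixed-point argument and energy conservation. See [11] for the gas alone; the particle adds only locally Lipschitz terms. Our theorem is an a priori estimate and does not use this construction.

**Theorem A.** *Assume (W) and (Φ). For all $E,\varepsilon>0$ there is $C=C(\varepsilon,E,M,W,\Phi)$ such that every solution of (1) of energy at most $E$ satisfies*

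$$
|X_t-X_s|\le(c+\varepsilon)|t-s|+C\qquad\text{for all }s,t\in\mathbb R .
$$

Thus the mean velocity over every time window of length $C/\varepsilon$ has modulus at most $c+2\varepsilon$. No smallness of the data or of $W$ is assumed, and the gas may contain vortices. Section 5 shows that the constant $c$ is optimal when $m\le1/2$, and that (W) cannot be replaced by $\int W\ne0$.

### 1.4 The Bogoliubov limit

For (2), set $\alpha=2|D|^{-1}\omega(D)\operatorname{Re}\beta+i|D|\operatorname{Im}\beta$. Then $\|\alpha\|_2^2=\|\nabla\beta\|_2^2+4c^2\|\operatorname{Re}\beta\|_2^2$. With $f^X=f(\cdot-X)$, and with inner products antilinear in the first slot, (2) becomes

$$
i\dot\alpha=\omega(D)\alpha+|D|W^{X},\qquad M\ddot X=\operatorname{Re}\big\langle\nabla|D|\omega(D)^{-1}W^X,\alpha\big\rangle. \tag{3}
$$

Finite energy means $\alpha_0\in L^2$. Picard iteration and conservation of

$$
\tfrac M2|\dot X|^2+\tfrac12\|\alpha\|_2^2+\operatorname{Re}\langle|D|\omega^{-1}W^X,\alpha\rangle
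$$

give a global solution for which $\|\alpha_t\|_2$, $|\dot X_t|$ and $|\ddot X_t|$ are bounded. For $|v|<c$ there is a travelling wave with profile $\alpha_v=-(\omega(D)-v\cdot D)^{-1}|D|W$.

**Theorem B.** *Let $c\ge0$, and let $W$ be a real Schwartz function with $\hat W(k)\ne0$ for $k\neq0$. Every finite-energy solution of (2) has the following properties.*

1. $\limsup_{t\to\infty}|\dot X_t|\le c$.
2. *If $c=0$, then $\dot X_t\to0$ and $\|\beta_t-e^{it\Delta/2}\beta_0-2\Delta^{-1}W^{X_t}\|_\infty\to0$.*
3. *If $\limsup_{t\to\infty}|\dot X_t|<c$, then $\dot X_t$ has a limit $v$, and there is $\alpha_+\in L^2$ with $\|\alpha_t-\alpha_v^{X_t}-e^{-it\omega(D)}\alpha_+\|_2\to0$.*

The condition on $\hat W$ is essentially the Wiener condition used in [4, 12]. It holds for Gaussians.

We prove no decay rates. We do not prove convergence of $\dot X_t$ when $\limsup|\dot X_t|=c>0$, and for (1) we control the time-averaged velocity rather than the instantaneous one.

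### 1.5 Methods

For Theorem A we regard the nonlinear terms as a stress that drives sound waves, as in Lighthill's acoustic analogy [13]. Near the particle this stress is positive. If the particle is supersonic on average, we construct a sound wave that is almost convex near the particle and almost flat far from it. Pairing with this wave gives a quantity that grows linearly in time, although it is $O(\sqrt T)$. The use of long waves on the Cherenkov cone is a time-dependent counterpart of Gravejat's argument [8].

For Theorem B, the strategy of studying non-radiating limits and then using orbital stability goes back to Komech, Spohn and Kunze [12] for the wave equation. The new ingredient is a strong maximum principle for the speed of a non-radiating curve.

## 2. A positive stress

Fix $E$. In Sections 2 and 3, constants may depend on $E,M,W,\Phi$. Let $j=\operatorname{Im}\bar\psi\nabla\psi$ and $V=\sqrt{2E/M}$. Then

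$$
|\dot X|\le V,\qquad \|\nabla\psi\|_2+\|j\|_{H^{-1}}+\|\nabla\eta\|_{H^{-1}}\le C,\qquad \|\eta\|_2\le C\ \text{ if }c>0. \tag{4}
$$

Indeed, all terms in the energy are nonnegative, and $\bar\psi\nabla\psi=\frac12\nabla\eta+ij$ is bounded in $L^2+L^{3/2}\subset H^{-1}$. If $c>0$, the interaction energy controls $\hat\eta$ on $|k|\le1$, and $\|\nabla\eta\|_{H^{-1}}$ controls the rest.

Fix $v\in\mathbb R^3$ with $|v|\le V$. Let $z$ be a standard Gaussian vector in $\mathbb R^3$. Define the *stress* $\Sigma_t$ by its action on bounded continuous fields $B$ of real symmetric matrices:

$$
\begin{aligned}
\Sigma_t[B]={}&\int\nabla\bar\psi\cdot B\nabla\psi\,dx+M(\dot X-v)\cdot B(X)(\dot X-v)\\
&+\int\rho(X+y)\frac{|\nabla W(y)|}{|y|}\int_0^1y\cdot B(X+\theta y)y\,d\theta\,dy\\
&+\frac12\int\mu(d\sigma)\,\mathbb E\int\eta(x)\,\eta(x+\sqrt\sigma z)\int_0^1z\cdot B(x+\theta\sqrt\sigma z)z\,d\theta\,dx .
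\end{aligned}\tag{5}
$$

Taking absolute values in each term gives a positive measure $|\Sigma_t|$ on $\mathbb R^3$ with $|\Sigma_t[B]|\le\int|B|\,d|\Sigma_t|$. By (4), its total mass is at most a constant $C_0$.

**Lemma 1.** *Let $\phi$ be a real solution of $\partial_t^2\phi+\omega(D)^2\phi=0$, smooth in $t$ with values in the Schwartz space. Put*

$$
I(t)=\int(j\cdot\nabla\phi-\eta\,\partial_t\phi)\,dx+M(\dot X_t-v)\cdot\nabla\phi(t,X_t).
$$

*Then*

$$
I'(t)=\Sigma_t[\nabla^2\phi]+M(\dot X_t-v)\cdot(\partial_t+v\cdot\nabla)\nabla\phi(t,X_t). \tag{6}
$$

*Proof.* The local conservation laws are $\partial_t\eta+\nabla\cdot j=0$ and

$$
\partial_tj+\operatorname{div}\operatorname{Re}(\nabla\bar\psi\otimes\nabla\psi)=\tfrac14\nabla\Delta\eta-\nabla\Phi*\eta-\eta\,\nabla\Phi*\eta-\rho\nabla W^X .
$$

They follow by mollifying (1) in $x$. The limit is justified because $(W^X+\Phi*\eta)\psi\in L^2_{\rm loc}$ and $\nabla\psi\in L^2$.

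Now differentiate $I$. The terms $\int j\cdot\nabla\partial_t\phi$ cancel. The terms linear in $\eta$ that do not involve $W$ add up to $-\int\eta(\partial_t^2\phi+\omega^2\phi)=0$. The divergence term gives the first term of (5).

The two terms containing $W$ add up to

$$
-\int\rho(X+y)\,\nabla W(y)\cdot\big(\nabla\phi(X+y)-\nabla\phi(X)\big)dy .
$$

By (W), $-\nabla W(y)=|\nabla W(y)|\,y/|y|$, so this is the second line of (5).

The Gaussian density $g_\sigma$ of variance $\sigma>0$ satisfies $\nabla g_\sigma(x)=-xg_\sigma(x)/\sigma$. Symmetrizing,

$$
-\int\eta\,\nabla\phi\cdot\nabla g_\sigma*\eta=\frac1{2\sigma}\iint\eta(x)\eta(x')g_\sigma(x'-x)\,(x'-x)\cdot\big(\nabla\phi(x')-\nabla\phi(x)\big).
$$

For $\sigma=0$ the left side is $\frac12\int\eta^2\Delta\phi$. Integration in $\mu$ gives the third line of (5).

Finally, $\frac d{dt}\nabla\phi(t,X_t)=(\partial_t+v\cdot\nabla)\nabla\phi+\nabla^2\phi\,(\dot X-v)$, which gives the remaining terms. ∎

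Let $\zeta_r(x)=\min\{1,(2-|x-X_t|/r)_+\}$. This cutoff has Lipschitz constant $1/r$.

**Lemma 2.** *There are $\kappa,r_0>0$ such that $\Sigma_t[\zeta_rA]\ge\kappa\operatorname{tr}A$ for all solutions of energy at most $E$, all $t$, all $r\ge r_0$, and all constant matrices $A\ge0$.*

*Proof.* It suffices to take $A=n\otimes n$ with $|n|=1$, and $X_t=0$. Only the last line of (5) can be negative. We estimate it for fixed $\sigma$.

Write $z=sn+z_\perp$. The vector $\sqrt\sigma z_\perp$ has the law of $y'-y''$, where $y',y''$ are independent centred Gaussians in $n^\perp$ with variance $\sigma/2$ in each coordinate. Let $\Lambda f(x)=\mathbb Ef(x+y')$. Substitute $x\mapsto x+y''$ and move the argument of $\zeta_r$ to $x$, at a cost of at most $C\|\eta\|_2^2/r$. The term becomes

$$
\tfrac12\,\mathbb E\Big[s^2\int\zeta_r(x)\,\Lambda\eta(x)\,\Lambda\eta(x+\sqrt\sigma sn)\,dx\Big]+O(1/r).
$$

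Put $a=(\Lambda\rho(x))^{1/2}$ and $b=(\Lambda\rho(x+\sqrt\sigma sn))^{1/2}$. The product of the two $\Lambda\eta$ factors is

$$
(a^2-1)(b^2-1)=(ab-1)^2-(a-b)^2\ge-(a-b)^2 .
$$

The triangle inequality in $L^2$ of the variable $y'$ gives

$$
(a-b)^2\le\sigma s^2\int_0^1\Lambda|\partial_n\psi|^2(x+\theta\sqrt\sigma sn)\,d\theta .
$$

Move the argument of $\zeta_r$ once more, use $\mathbb Es^4=3$, and integrate in $\mu$. The last line of (5) is then at least $-\frac32m\int\zeta_r|\partial_n\psi|^2-C/r$. Hence

$$
\Sigma_t[\zeta_r\,n\otimes n]\ge\int_{|y|<r}\Big((1-\tfrac32m)|\partial_n\psi|^2+\rho\,|\nabla W|\frac{(n\cdot y)^2}{|y|}\Big)dy-\frac Cr .
$$

Suppose the lemma fails. Then this integral tends to zero along some sequence $(\psi_i,n_i,r_i)$ with $r_i\to\infty$. Pass to a subsequence such that $n_i\to n$ and $\psi_i-1\to u$ weakly in $\dot H^1$ and strongly in $L^2_{\rm loc}$. Then $\partial_nu=0$ and $u\in L^6$, so $u=0$. It follows that $\int|\nabla W|(n\cdot y)^2|y|^{-1}dy=0$, contradicting $W\not\equiv0$. ∎

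## 3. Proof of Theorem A

Let $\mathcal D(T)$ be the supremum of $|X_T-X_0|$ over all solutions of energy at most $E$. It is subadditive and at most $VT$. Hence

$$
w:=\lim_{T\to\infty}\mathcal D(T)/T=\inf_{T>0}\mathcal D(T)/T .
$$

The theorem is equivalent to $w\le c$. **Suppose that $w>c$.** Put $v=we_1$ and $\gamma=(w-c)/4$. By rotation invariance, for each $T$ we can choose a solution with

$$
e_1\cdot(X_T-X_0)\ge wT-1. \tag{7}
$$

All constants below are uniform in these choices.

### 3.1 The fastest trajectories are almost straight

**Lemma 3.** *For each $\delta>0$ there is $L>0$ such that, for all large $T$, the closed set*

$$
G=\{s\in[0,T]:\ |X_t-X_s-(t-s)v|\le\delta|t-s|+L\ \text{ for all }t\in[0,T]\}
$$

*has measure at least $(1-\delta)T$.*

*Proof.* For small $\epsilon>0$, choose $C_\epsilon\ge1$ with $\mathcal D(\tau)\le(w+\epsilon^2)\tau+C_\epsilon$ for all $\tau$. Put $L_0=C_\epsilon/\epsilon^2$. Call $[a,b]\subset[0,T]$ *slow* if $b-a\ge L_0$ and $e_1\cdot(X_b-X_a)\le(w-\epsilon)(b-a)$.

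A disjoint family of slow intervals has at most $T/L_0$ members. If its total length is $S$, then (7) gives

$$
wT-1\le(w-\epsilon)S+(w+\epsilon^2)(T-S)+(T/L_0+1)C_\epsilon .
$$

So $S\le3\epsilon T$ for large $T$. By Vitali's covering lemma, all slow intervals lie in a set of measure at most $15\epsilon T$.

Let $s$ lie outside this set, and let $|t-s|\ge L_0$. Then $q=(X_t-X_s)/(t-s)$ satisfies $q_1\ge w-\epsilon$ and $|q|\le w+2\epsilon^2$. Therefore $|q-v|^2\le2w\epsilon+4w\epsilon^2+4\epsilon^4$. Choose $\epsilon$ so that this is at most $\delta^2$ and $15\epsilon\le\delta$. Taking $L=2VL_0$ covers the case $|t-s|<L_0$. ∎

### 3.2 Long sound waves

Fix a nonzero radial $\chi\ge0$ in $C_c^\infty(\{1<|k|<2\})$. Put $\omega_h(k)=\omega(hk)/h$ and $\omega_0(k)=c|k|$. Then $\omega_h\to\omega_0$ in $C^\infty$ on the support of $\chi$. Define

$$
p_h(\tau,\xi)=-\int\chi(k)\cos(\tau\omega_h(k))\,e^{ik\cdot\xi}dk,\qquad K_h=\partial^2p_h,
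$$

where $\partial^2$ is the space-time Hessian. For some $h_0>0$, uniformly in $0\le h\le h_0$,

$$
|K_h(\tau,\xi)|\le C(1+|\tau|)^{-2}\quad\text{if }|\xi|\ge(c+\gamma)|\tau|\text{ or }|\tau|\le1, \tag{8}
$$

$$
|K_h|\le C(1+|\tau|)^{-1}\ \text{ if }c>0,\qquad |K_h|\le C(1+|\xi|)^{-3/2}\ \text{ if }c=0. \tag{9}
$$

Moreover, for each fixed $0<h\le h_0$,

$$
|K_h(\tau,\xi)|\le C_h(1+|\tau|+|\xi|)^{-3/2}. \tag{10}
$$

These are standard oscillatory-integral bounds:

* Estimate (8) follows from non-stationary phase, since $|\nabla\omega_h|\to c$.
* For $c>0$, (9) follows from non-stationary phase when $|\xi|\le c|\tau|/2$. Otherwise integrate over spheres first, which gives $O((1+|\xi|)^{-1})$.
* For $c=0$ we have $\omega_h=h|k|^2/2$. The usual Schrödinger estimate gives $O((1+h|\tau|+|\xi|)^{-3/2})$, hence (9).
* For (10), the radial profile of $\omega$ extends analytically across $0$ and is not linear. So $\omega'$ and $\omega''$ do not vanish on $(0,2h_0]$ if $h_0$ is small. The Hessian of $\omega_h$ is then nondegenerate, and stationary phase applies.

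The proof of (10) works for either exponential $e^{\pm i\tau\omega_h}$ and any smooth amplitude supported in the annulus.

By (8), the matrix $\mathbf A=\int_{\mathbb R}K_0(\tau,v\tau)\,d\tau$ is well defined. Fourier inversion in $\tau$ shows that its spatial block is

$$
A=\frac{2\pi}{\sqrt{w^2-c^2}}\int_{\{v\cdot k=c|k|\}}k\otimes k\ \chi(k)\,dS(k). \tag{11}
$$

Thus $A\ge0$. Since $w>c$, the cone meets the set where $\chi>0$, so $\operatorname{tr}A>0$. We also have

$$
\int_{\mathbb R}\big((\partial_\tau+v\cdot\nabla)\nabla p_0\big)(\tau,v\tau)\,d\tau=0, \tag{12}
$$

because the integrand is the derivative of $\nabla p_0(\tau,v\tau)$, which vanishes at $\pm\infty$.

### 3.3 The test function

Fix $0<\delta\le\min(1,\gamma,h_0)$, and take $L$ and $G$ from Lemma 3. Call $h>0$ *admissible* if $h\le\delta\min(1,1/L,1/r_0)$. For such $h$, put

$$
\phi(t,x)=h^{-1}\int_Gp_h\big(h(t-s),h(x-X_s)\big)\,ds .
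$$

This is a real solution of $\partial_t^2\phi+\omega(D)^2\phi=0$ to which Lemma 1 applies. With $\tau=h(t-s)$ and $\xi=h(x-X_s)$,

$$
\partial^2\phi(t,x)=\int_GK_h(\tau,\xi)\,h\,ds .
$$

**Lemma 4.** *For large $T$ and all $t\in[0,T]$ the following hold, with $C$ independent of $\delta,h,T$.*

1. $|\partial^2\phi(t,x)|\le C$ *for all $x$.*
2. *There is $R(h)\ge2\delta/h$, independent of $T$, such that $|\partial^2\phi(t,x)|\le\delta$ when $|x-X_t|\ge R(h)$.*
3. *If $|x-X_t|\le\delta/h$, then $|\partial^2\phi(t,x)-\mathbf A|\le\nu(\delta)+e(t)$. Here $\nu(\delta)\to0$ as $\delta\to0$, and $\int_0^Te\,dt\le C\delta T+C_h\log T$.*
4. $|I(t)|\le C_h\sqrt T$.

*Proof.* 1. Suppose $c>0$. The times $s$ with $|\xi|\ge(c+\gamma)|\tau|$ contribute $O(1)$ by (8). For the other $s\in G$, the definition of $G$ gives

$$
2\gamma|\tau|-1\le h|x-X_t|\le(V+c+\gamma)|\tau| .
$$

So $1+|\tau|$ is comparable to the fixed number $1+h|x-X_t|$. By (9), these times also contribute $O(1)$.

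Suppose $c=0$, and let $s'$ minimize $|x-X_s|$ over $G$. Then $2|\xi|\ge h|X_s-X_{s'}|\ge\frac w2h|s-s'|-1$. Now use (9).

2. Since $|x-X_t|\le|x-X_s|+V|t-s|$, estimate (10) gives $|\partial^2\phi|\le C_h(1+|x-X_t|)^{-1/2}$.

3. For such $x$ and $s\in G$ we have $|\xi-v\tau|\le\delta(|\tau|+2)$. Estimate (8) applies throughout this region. By dominated convergence,

$$
\nu(\delta):=\int_{\mathbb R}\ \sup_{0\le h\le\delta,\ |\xi-v\tau|\le\delta(|\tau|+2)}|K_h(\tau,\xi)-K_0(\tau,v\tau)|\,d\tau\longrightarrow0\qquad(\delta\to0).
$$

The times missing from $G$ contribute at most $e(t):=C\int_{\mathbb R\setminus G}(1+h|t-s|)^{-2}h\,ds$. Lemma 3 gives the stated bound on $\int_0^Te$.

4. The spatial Fourier transform of $\phi$ is supported in $h\le|k|\le2h$. By (4) and Bernstein's inequality, $|I|\le C_h(\|\phi\|_2+\|\partial_t\phi\|_2)$. Split the cosine into two exponentials. For either one, the $L^2$ inner product of the waves indexed by $s$ and $s'$ is at most $C_h(1+|s-s'|)^{-3/2}$, as in (10). The same holds for their time derivatives. Integrating over $G\times G$ gives $\|\phi\|_2^2+\|\partial_t\phi\|_2^2\le C_hT$. ∎

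### 3.4 Conclusion

Let $N=\lceil1/\delta\rceil$. Choose admissible $h_1>\dots>h_N$, independently of $T$, with $\delta/h_{i+1}>R(h_i)$. The shells

$$
\Omega_i(t)=\{x:\ \delta/h_i<|x-X_t|<R(h_i)\}
$$

are disjoint. So for each $T$ there is an index $i$ with

$$
\int_0^T|\Sigma_t|(\Omega_i(t))\,dt\le C_0\delta T .
$$

Use $h=h_i$ and $r=\delta/h\ge r_0$, and write

$$
\Sigma_t[\nabla^2\phi]=\Sigma_t[\zeta_rA]+\Sigma_t[\nabla^2\phi-\zeta_rA].
$$

The first term is at least $\kappa\operatorname{tr}A$, by Lemma 2. Estimate the second with Lemma 4, using part 3 on the inner ball, part 1 on the shell, and part 2 outside. By (12) and part 3, the last term of (6) is $O(\nu(\delta)+e(t))$. Altogether,

$$
I'(t)\ge\kappa\operatorname{tr}A-C\big(\nu(\delta)+e(t)+\delta+|\Sigma_t|(\Omega_i(t))\big).
$$

Integrate over $[0,T]$, divide by $T$, and let $T\to\infty$. Only finitely many values of $h$ occur, so part 4 gives

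$$
0\ge\kappa\operatorname{tr}A-C(\nu(\delta)+\delta).
$$

The quantities $\kappa$, $A$ and $C$ do not depend on $\delta$. For small $\delta$ this is a contradiction, which proves Theorem A. ∎

## 4. Proof of Theorem B

Now $\omega^2=c^2|k|^2+|k|^4/4$. Write $U_t=e^{-it\omega(D)}$, and let $\mathcal S_0$ be the set of $f$ with $\hat f\in C_c^\infty(\mathbb R^3\setminus\{0\})$.

For the dyadic Littlewood–Paley projections $P_N$ we have

$$
\|U_tP_Nf\|_\infty\le C\min(N^3,|t|^{-3/2})\|P_Nf\|_1. \tag{13}
$$

The first bound is Bernstein's. The second is the dispersive estimate, classical for $c=0$ and proved in [14] for $c>0$. Hence, for Schwartz $f$,

$$
\int\|U_tf\|_\infty\,dt\le C\sum_NN\|P_Nf\|_1<\infty .
$$

Call a continuous curve $Y:\mathbb R\to\mathbb R^3$ *non-radiating* if

$$
\int_{\mathbb R}(U_tf)(Y_t)\,dt=0\qquad\text{for all }f\in\mathcal S_0. \tag{14}
$$

This property is invariant under rotations and space-time translations. By (13), the identity (14) extends to all Schwartz $f$.

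### 4.1 Limit curves do not radiate

**Lemma 5.** *If $t_n\to\infty$ and $X_{t_n+t}-X_{t_n}\to Y_t$ for every $t$, then $Y$ is non-radiating.*

*Proof.* Given $f\in\mathcal S_0$, define $g\in\mathcal S_0$ by $\hat f=|k|\,\overline{\hat W}\,\hat g$. By the hypothesis on $\hat W$, this is a bijection of $\mathcal S_0$. From (3),

$$
\langle U_{-T}\alpha_T-\alpha_0,g\rangle=i\int_0^T(U_tf)(X_t)\,dt .
$$

The right side converges as $T\to\infty$, and $\alpha_T$ is bounded in $L^2$. So $U_{-T}\alpha_T$ converges weakly to some $\alpha_+\in L^2$.

Apply the identity to $g_n=U_{-t_n}g^{X_{t_n}}$:

$$
\langle\alpha_+-\alpha_0,g_n\rangle=i\int_{-t_n}^\infty(U_tf)(X_{t_n+t}-X_{t_n})\,dt .
$$

The sequence $g_n$ is bounded in $L^2$ and tends to zero in $L^\infty$, so the left side tends to zero. Dominated convergence gives (14). ∎

### 4.2 Comparison with the Schrödinger flow

Put $a=c^2$. We use the Laplace transform formula [15, §29.3]

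$$
e^{-t\sqrt{p^2+a^2}}=e^{-tp}-\int_t^\infty\frac{at\,J_1(a\sqrt{s^2-t^2})}{\sqrt{s^2-t^2}}\,e^{-ps}ds\qquad(t>0,\ \operatorname{Re}p>0).
$$

The kernel is integrable. So we may let $p\to i(a+|k|^2/2)$, and then $\sqrt{p^2+a^2}\to i\omega(k)$. Complex conjugation handles $t<0$. Thus, for Schwartz $f$ and $S(s,\cdot)=e^{is\Delta/2}f$,

$$
(U_tf)(y)=e^{-iat}S(t,y)-\int_1^\infty\mathcal J_t(u)\,S(tu,y)\,du, \tag{15}
$$

where

$$
\mathcal J_t(u)=\frac{a|t|J_1(a|t|\sqrt{u^2-1})}{\sqrt{u^2-1}}\,e^{-iatu}.
$$

When $c=0$ the integral is absent. Let $\Gamma(s,y)=(is)^{-3/2}e^{i|y|^2/(2s)}$, with the principal branch.

**Lemma 6.** *For $t\ne0$, $y\in\mathbb R^3$ and $B:[1,\infty)\to\mathbb C$,*

$$
\Big|\int_1^\infty\mathcal J_t(u)\,\Gamma(tu,y)B(u)\,du\Big|\le C(1+|t|)^{-37/36}\big(\sup|B|+\operatorname{Var}B\big).
$$

*Proof.* Assume $a>0$ and normalize the last factor to $1$. For $|t|\le2^9$, the bound $|J_1(x)|\le x/2$ gives $O(|t|^{1/2})$.

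For larger $|t|$, use $J_1(x)=x^{-1/2}(c_+e^{ix}+c_-e^{-ix})+O(x^{-3/4})$, which holds for all $x>0$. The error contributes $O(|t|^{-5/4})$. The main terms are constant multiples of

$$
|t|^{-1}\int_1^\infty e^{it\Psi(u)}(u^2-1)^{-3/4}u^{-3/2}B(u)\,du,\qquad\Psi=\pm a\sqrt{u^2-1}-au+\frac{|y|^2}{2t^2u}.
$$

A computation gives $(u^3\Psi'')'=\pm3au^2(u^2-1)^{-5/2}$, independently of $y$.

Let $N=|t|^{1/9}$. On $[1+1/N,N]$ this derivative has fixed sign and modulus at least $3aN^{-3}$. Hence $|\Psi''|\ge3aN^{-7}$ there, except on one interval of length at most $2/N$. That interval and the complement of $[1+1/N,N]$ contribute $O(N^{-1/4})$ to the integral.

At most two intervals remain. On each, the amplitude has supremum and variation $O(N^{3/4})$. Van der Corput's second-derivative test gives $O(|t|^{-1/2}N^{7/2}N^{3/4})$. Both contributions are $O(|t|^{-1/36})$. ∎

### 4.3 A strong maximum principle

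**Proposition 7.** *Let $Y$ be non-radiating, with $\dot Y$ Lipschitz. If $|\dot Y|$ attains its supremum, then $\dot Y$ is constant.*

*Proof.* We may assume $Y_0=0$, $\dot Y_0=v=we_1$ and $|\dot Y|\le w$, with $w>0$. We show that $\dot Y=v$ near $t=0$. The same argument then shows that the closed set $\{\dot Y=v\}$ is open, which proves the proposition.

*Step 1: test solutions.* For $\ell\ge1$ let

$$
H_\ell(p)=1-\frac{(p_1+ip_2)^\ell+(p_1-ip_2)^\ell}{2w^\ell}.
$$

Then $H_\ell(v)=0$, and $0\le H_\ell\le2$ on the real ball $|p|\le w$. For $0<\epsilon\le1$ define

$$
S_\epsilon(s,y)=e^{i(v\cdot y-w^2s/2)}(\epsilon+is)^{-3/2}\exp\Big(-\frac{|y-vs|^2}{2(\epsilon+is)}\Big)H_\ell\Big(v+\frac{y-vs}{s-i\epsilon}\Big).
$$

This solves the free Schrödinger equation with Schwartz data. Indeed, $(\partial_1\pm i\partial_2)^n$ acts on the solution $(\epsilon+is)^{-3/2}e^{-|y|^2/(2(\epsilon+is))}$ as multiplication by $\big(-(y_1\pm iy_2)/(\epsilon+is)\big)^n$. So $S_\epsilon$ is a Galilean boost of a linear combination of such derivatives.

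With $q=s/(s-i\epsilon)$ and $p=y/s$, direct substitution gives

$$
S_\epsilon(s,y)=\Gamma(s,y)\,F_\epsilon(q,p),\qquad F_\epsilon(q,p)=q^{3/2}e^{-\epsilon q|p-v|^2/2}H_\ell\big(v+q(p-v)\big).
$$

On $\{|q-\frac12|\le\frac12\}\times\{|p|\le w\}$, the function $F_\epsilon$ is Lipschitz uniformly in $\epsilon$, and $|F_\epsilon|\le C_\ell|p-v|$.

*Step 2: the limit $\epsilon\to0$.* Insert $f=S_\epsilon(0,\cdot)$ into (14) and use (15), with $\ell$ fixed.

We have $|Y_t/t|\le w$ and $|Y_t/t-v|\le C\min(1,|t|)$. So the first term of (15) is dominated by the integrable function $C_\ell|t|^{-3/2}\min(1,|t|)$.

In the second term, $s=tu$. As $u$ increases, $q$ moves monotonically along the circle $|q-\frac12|=\frac12$, and $p=Y_t/(tu)$ moves along a radius of the ball $|p|\le w$. Thus $u\mapsto F_\epsilon(q,p)$ has uniformly bounded supremum and variation. Lemma 6 supplies an integrable majorant in $t$.

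Let $\epsilon\to0$. Then $F_\epsilon(q,p)\to H_\ell(p)$, and

$$
\int e^{-iat}\Gamma(t,Y_t)\,H_\ell(Y_t/t)\,dt=\int\!\!\int_1^\infty\mathcal J_t(u)\,\Gamma(tu,Y_t)\,H_\ell\Big(\frac{Y_t}{tu}\Big)du\,dt. \tag{16}
$$

*Step 3: the limit $\ell\to\infty$.* Put $Z(t)=(Y_t\cdot e_1+iY_t\cdot e_2)/(wt)$, so that $|Z|\le1$. The function

$$
u\mapsto H_\ell\big(Y_t/(tu)\big)=1-u^{-\ell}\operatorname{Re}\big(Z(t)^\ell\big)
$$

has supremum at most $2$ and variation at most $1$. By Lemma 6, the right side of (16) is bounded independently of $\ell$.

The argument of $e^{-iat}\Gamma(t,Y_t)$ is $\mp3\pi/4+O(|t|)$ as $t\to0^\pm$. So its real part is at most $-\frac12|t|^{-3/2}$ for $0<|t|<t_0$, for some $t_0>0$. The region $|t|\ge t_0$ contributes a bounded amount to the left side of (16). Since $H_\ell(Y_t/t)\ge0$, we obtain

$$
\int_{|t|<t_0}|t|^{-3/2}\big(1-\operatorname{Re}(Z(t)^\ell)\big)\,dt\le C\qquad\text{for all }\ell .
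$$

Average over $\ell=1,\dots,n$ and let $n\to\infty$. The averages of $Z^\ell$ tend to zero unless $Z=1$. By Fatou's lemma,

$$
\int_{\{|t|<t_0,\ Z(t)\ne1\}}|t|^{-3/2}dt<\infty .
$$

Hence $Z(t_\pm)=1$ for some $t_-<0<t_+$. The mean of $e_1\cdot\dot Y$ over $[t_-,t_+]$ is therefore $w$. Since $|\dot Y|\le w$, we get $\dot Y=v$ on that interval. ∎

### 4.4 Proof of the three assertions

Let $w=\limsup_{t\to\infty}|\dot X_t|$. Choose $t_n\to\infty$ with $\dot X_{t_n}\to v$ and $|v|=w$. Since $\ddot X$ is bounded, a subsequence of $X_{t_n+\cdot}-X_{t_n}$ converges in $C^1_{\rm loc}$ to a curve $Y$. It has Lipschitz derivative, $\dot Y_0=v$, and $|\dot Y|\le w$. By Lemma 5 and Proposition 7, $Y_t=vt$. In particular,

$$
\dot X_{t_n+t}\to v\qquad\text{for every }t. \tag{17}
$$

**Assertion 1.** Suppose $w>c$. The set $\mathcal C=\{k\ne0:\omega(k)=v\cdot k\}$ is nonempty. It is a smooth surface, since on it $k\cdot(\nabla\omega-v)=|k|\omega'-\omega>0$. For $f\in\mathcal S_0$,

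$$
\int(U_tf)(vt)\,dt=(2\pi)^{-2}\int_{\mathcal C}\frac{\hat f}{|\nabla\omega-v|}\,dS .
$$

This is nonzero for suitable $f$, which contradicts Lemma 5.

**Assertion 2.** If $c=0$, assertion 1 gives $\dot X_t\to0$. We have

$$
\beta_t-e^{it\Delta/2}\beta_0=-i\int_0^te^{i\tau\Delta/2}W^{X_{t-\tau}}d\tau,\qquad2\Delta^{-1}W^{X_t}=-i\int_0^\infty e^{i\tau\Delta/2}W^{X_t}d\tau .
$$

For $\tau\le t$, the integrands differ in $L^\infty$ by at most $C(1+\tau)^{-3/2}\min(1,|X_t-X_{t-\tau}|)$. The tail $\tau>t$ is $O(t^{-1/2})$. Dominated convergence proves the claim.

**Assertion 3.** Suppose $w<c$. After shifting time, $|\dot X_t|\le w'<c$ for $t\ge0$. Put

$$
d_t=U_{-t}(\alpha_t-\alpha_v^{X_t}),\qquad Q=1-v\cdot D/\omega(D).
$$

The operator $Q$ is bounded, and $Q\ge1-w/c>0$. From (3),

$$
\dot d_t=U_{-t}\,(\dot X_t-v)\cdot\nabla\alpha_v^{X_t}.
$$

Moreover $Q\alpha_v=-|D|\omega^{-1}W$, and $\operatorname{Re}\langle\nabla|D|\omega^{-1}W,\alpha_v\rangle=0$ by Plancherel's theorem. Differentiation therefore shows that

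$$
M|\dot X_t-v|^2+\langle d_t,Qd_t\rangle\quad\text{is constant.} \tag{18}
$$

By (13) and density, $U_{-t}\alpha_v^{X_t}\rightharpoonup0$. So $d_t\rightharpoonup\alpha_+$, with $\alpha_+$ as in the proof of Lemma 5.

Write $\langle\dot d_s,\dot d_t\rangle$ as a Fourier integral in polar coordinates. The amplitude is smooth in the radius, decreases rapidly, and vanishes to fourth order at $0$. The radial derivative of the phase has modulus at least $(c-w')|t-s|$. Three integrations by parts give

$$
|\langle\dot d_s,\dot d_t\rangle|\le C|\dot X_s-v|\,|\dot X_t-v|\,(1+|t-s|)^{-3}.
$$

Now

$$
\|\alpha_+-d_T\|_2^2=\langle\alpha_+-d_0,\alpha_+-d_T\rangle-\int_0^T\!\!\int_T^\infty\langle\dot d_s,\dot d_t\rangle\,dt\,ds .
$$

Take $T=t_n$. The first term tends to zero by weak convergence, and the second by (17) and dominated convergence. So the constant in (18) is $\langle\alpha_+,Q\alpha_+\rangle$. Consequently, as $t\to\infty$,

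$$
M|\dot X_t-v|^2+\langle d_t-\alpha_+,Q(d_t-\alpha_+)\rangle=2\operatorname{Re}\langle\alpha_+-d_t,Q\alpha_+\rangle\to0 .
$$

This proves Theorem B. ∎

## 5. Sharpness of Theorem A

Look for solutions $X_t=vt$, $\psi=(\sqrt\rho\,e^{i\vartheta})(x-vt)$ with $\rho>0$. The field equation in (1) becomes

$$
\nabla\cdot\big(\rho(\nabla\vartheta-v)\big)=0,\qquad W=v\cdot\nabla\vartheta-\tfrac12|\nabla\vartheta|^2+\frac{\Delta\sqrt\rho}{2\sqrt\rho}-\Phi*\eta. \tag{19}
$$

If $\eta\in H^4$ and $\nabla\vartheta\in H^2$, the force on the particle vanishes automatically. Indeed, by (19),

$$
\int W\partial_i\eta=\int\eta\,(\nabla\vartheta-v)\cdot\nabla\partial_i\vartheta=\int\Delta\vartheta\,\partial_i\vartheta=0 .
$$

**Every subsonic speed occurs.** Let $m\le1/2$ and $|v|<c$. Let $\Pi$ be the orthogonal projection onto gradient fields, and put $b=\nabla\vartheta$. The first equation in (19) reads $b+\Pi(\eta(b-v))=0$.

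Linearize (19) at $(\eta,b)=0$ in $H^4\times\Pi H^2$ and eliminate $b$. The resulting operator on $\eta$ has symbol $-(\omega^2-(v\cdot k)^2)/|k|^2$, whose modulus is comparable to $1+|k|^2$. The implicit function theorem gives a finite-energy solution with velocity $v$ for every $W$ that is small in $H^2$. Hence Theorem A is false with any smaller constant in place of $c$.

**The condition $\int W\ne0$ is not enough.** Let $v=we_1$ with any $w>0$. Take a nonzero $\vartheta\in C_c^\infty$ that is odd in $x_1$ and satisfies $|\nabla\vartheta|<w$. Solve the first equation in (19) along streamlines, with $\rho=1$ for large $x_1$.

The streamlines are even graphs over $x_1$. Along them, $d\log\rho/dx_1=-\Delta\vartheta/(\partial_1\vartheta-w)$ is odd. So $\eta\in C_c^\infty$. The second equation in (19) now defines a Schwartz potential $W$, in general not radial, for which the particle moves forever at speed $w$.

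Testing the first equation against $x_1$ and $\vartheta$ gives $\int\eta=w^{-2}\int\rho|\nabla\vartheta|^2>0$. Hence

$$
\int W\le-\tfrac12\int|\nabla\vartheta|^2+\int\frac{|\nabla\sqrt\rho|^2}{2\rho}.
$$

Under the scaling $\vartheta\mapsto\lambda\vartheta(\cdot/\lambda)$, $\rho\mapsto\rho(\cdot/\lambda)$, the two terms scale as $\lambda^3$ and $\lambda$. So $\int W<0$ for large $\lambda$. Frictionless supersonic obstacles were found earlier in one dimension [16].

## References

1. J. Fröhlich, Z. Gang, A. Soffer, *Some Hamiltonian models of friction*, arXiv:1011.1283.
2. J. Fröhlich, Z. Gang, A. Soffer, *Friction in a model of Hamiltonian dynamics*, arXiv:1110.6550.
3. D. Egli, Z. Gang, *Some Hamiltonian models of friction II*, arXiv:1108.5545.
4. D. Egli, J. Fröhlich, Z. Gang, A. Shao, I. M. Sigal, *Hamiltonian dynamics of a particle interacting with a wave field*, arXiv:1211.6154.
5. J. Fröhlich, Z. Gang, *Ballistic motion of a tracer particle coupled to a Bose gas*, arXiv:1302.0429.
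6. J. Fröhlich, Z. Gang, *Emission of Cherenkov radiation as a mechanism for Hamiltonian friction*, arXiv:1311.6377.
7. T. Léger, *Scattering for a particle interacting with a Bose gas*, arXiv:1902.03012.
8. P. Gravejat, *A non-existence result for supersonic travelling waves in the Gross–Pitaevskii equation*, Comm. Math. Phys. 243 (2003).
9. M. Mariş, *Nonexistence of supersonic traveling waves for nonlinear Schrödinger equations with nonzero conditions at infinity*, SIAM J. Math. Anal. 40 (2008).
10. A. de Laire, *Nonexistence of traveling waves for a nonlocal Gross–Pitaevskii equation*, arXiv:1105.2726.
11. P. Gérard, *The Cauchy problem for the Gross–Pitaevskii equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006); A. de Laire, *Global well-posedness for a nonlocal Gross–Pitaevskii equation with non-zero condition at infinity*, Comm. Partial Differential Equations 35 (2010).
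12. A. Komech, H. Spohn, M. Kunze, *Long-time asymptotics for a classical particle interacting with a scalar wave field*, Comm. Partial Differential Equations 22 (1997); A. Komech, H. Spohn, *Soliton-like asymptotics for a classical particle interacting with a scalar wave field*, Nonlinear Anal. 33 (1998).
13. M. J. Lighthill, *On sound generated aerodynamically I*, Proc. Roy. Soc. London A 211 (1952).
14. S. Gustafson, K. Nakanishi, T.-P. Tsai, *Scattering for the Gross–Pitaevskii equation*, Math. Res. Lett. 13 (2006).
15. M. Abramowitz, I. Stegun, *Handbook of Mathematical Functions*, National Bureau of Standards, 1964.
16. C. K. Law, C. M. Chan, P. T. Leung, M.-C. Chu, Phys. Rev. Lett. 85 (2000), 1598.
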